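\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\bs}{\mathbf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\sumflat}{\sideset{}{^\flat}\sum}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sym}{sym}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}

\begin{document}

\title{Simultaneous non-vanishing of seven twisted modular $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi_1,\ldots,\chi_6$ be arbitrary primitive Dirichlet characters. Assuming the Generalized Riemann Hypothesis, we show that $L(1/2,f)\prod_{j=1}^6L(1/2,f\otimes\chi_j)\neq0$ for a positive proportion of the newforms $f$ of a given even weight and of level at most $Q$. It follows, under the same hypothesis, that for any cyclic number field $\mathbb K$ of degree at most $13$ and a positive proportion of levels $q$, the Jacobian $J_0(q)$ has a quotient of dimension $\gg q$ with only finitely many $\mathbb K$-rational points. The main step is an asymptotic formula, with a power saving, for a twisted seventh moment averaged over the level.
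\end{abstract}

\allowdisplaybreaks
\maketitle

\section{Introduction}

The vanishing of a modular $L$-function at the central point is tied to the existence of rational points. If $f$ is a newform of weight $2$ and $A_f$ is the associated abelian variety, then Kato \cite{Ka} proved that $A_f$ has finitely many points over an abelian number field $\mathbb K$ provided that $L(1/2,f\otimes\chi)\ne0$ for every character $\chi$ of $\mathbb K$. This leads to the following problem. Given finitely many Dirichlet characters, are the corresponding twisted central values all non-zero for a positive proportion of newforms?

For a single $L$-function and prime level $q$, Duke \cite{Du} obtained non-vanishing for a proportion $\gg(\log q)^{-2}$ of the forms. Positive proportions were then found by Kowalski and Michel \cite{KM}, VanderKam \cite{Va}, and Iwaniec and Sarnak \cite{IS}. Michel and VanderKam \cite{MV} solved the problem for three characters satisfying some technical conditions, with applications to quotients of $J_0(q)$ over cyclic fields of small degree. At a single level the range of known asymptotic formulas ends with the fourth moment, which was mollified by Kowalski, Michel and VanderKam \cite{KMV}. For the fifth moment there are the upper bounds of K\i ral and Young \cite{KY} and of Blomer and Khan \cite{BK}.

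More can be said after averaging over the level. Under the Generalized Riemann Hypothesis (GRH), Baluyot, Chandee and Li \cite{BCL} computed the one-level density of the zeros in this larger family for Fourier support in $(-4,4)$, which is twice the range of Iwaniec, Luo and Sarnak \cite{ILS}. A proportion of non-vanishing for each twist separately would have to exceed $6/7$ in order to handle seven twists at once, and we know of no such result for this family. For the family of Dirichlet characters to a prime modulus, Bui, Florea and Milinovich \cite{BFM} have shown under GRH that four Dirichlet $L$-functions are simultaneously non-zero a positive proportion of the time.

In this paper we solve the problem, under GRH and on average over the level, for any seven characters one of which is trivial. Fix an even integer $k\geq2$, and let $H_k^*(q)$ be the set of newforms of weight $k$, level $q$ and trivial nebentypus. There are $\asymp Q^2$ such forms with $q\leq Q$. By GRH we mean that there are no zeros with $\Re s>1/2$ of Dirichlet $L$-functions, of the $L$-functions of holomorphic and Maass newforms of any level and nebentypus, or of the symmetric square $L$-functions of holomorphic newforms. We do not assume the Ramanujan conjecture for Maass forms.

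\begin{thm}\label{mainthm}
Assume GRH. Let $\chi_1,\ldots,\chi_6$ be primitive Dirichlet characters, and let $D$ be the least common multiple of their conductors. If $Q$ is sufficiently large, then
\[
\sum_{\substack{q\leq Q\ \text{square-free}\\ q\equiv-1\ (\mathrm{mod}\ D)}}\Big|\Big\{f\in H_k^*(q):\ L(\tfrac12,f)\prod_{j=1}^6L(\tfrac12,f\otimes\chi_j)\neq0\Big\}\Big|\gg Q^2.
\]
\end{thm}

There is no condition on the orders, parities or conductors of the characters. The congruence on $q$ ensures that all the quadratic twists have the same root number as $f$. The theorem has the following consequence.

\begin{thm}\label{rankthm}
Assume GRH. Let $\mathbb K$ be an abelian number field of degree at most $13$ whose Galois group is neither $(\mathbb Z/2)^3$ nor $\mathbb Z/2\times\mathbb Z/6$. Then, for a set of integers $q$ of positive lower density, the new part of $J_0(q)$ has a quotient $A$ over $\mathbb Q$ such that $\dim A\gg q$ and $A(\mathbb K)$ is finite.
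\end{thm}

For example, $\mathbb K$ may be any cyclic field of degree at most $13$, such as $\mathbb Q(\mu_{11})$ or $\mathbb Q(\mu_{13})$. We stress that, in contrast with \cite{MV}, our results are conditional and need the average over $q$. The proportions are very small and we do not compute them. Our method does not reach eight characters.

Theorem \ref{mainthm} is deduced from three statements about moments. In these, $\chi_0$ is the trivial character, $D_j$ is the conductor of $\chi_j$, and we suppose that
\begin{equation}\label{distinct}
\chi_i\notin\{\chi_j,\overline{\chi_j}\}\qquad(0\leq i<j\leq6).
\end{equation}
Fix a smooth function $W\geq0$, supported in $[1/2,1]$ and not identically zero. Put
\[
\cL(f)=\prod_{j=0}^6L(\tfrac12,f\otimes\chi_j),\qquad \omega_f=\frac{2\pi^2}{(k-1)qL(1,\sym^2f)},
\]
and, for any function $\Psi$ on newforms,
\[
\langle\Psi\rangle=\frac1Q\sumflat_qW\Big(\frac qQ\Big)\sum_{f\in H_k^*(q)}\omega_f\Psi(f).
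\]
The symbol $\flat$ restricts the sum to square-free $q\equiv-1\pmod D$.

We write $\lambda(n)=\lambda_f(n)$ for the normalized Hecke eigenvalues, and
\[
L_p(s,\chi)=\big(1-\lambda(p)\chi(p)p^{-s}+\one_{p\nmid q}\chi(p)^2p^{-2s}\big)^{-1}.
\]
For a function of finitely many $\lambda(p)$, let $\E_q$ denote its expectation when the $\lambda(p)$ are independent random variables, with the Sato--Tate law on $[-2,2]$ if $p\nmid q$, and equal to $\pm p^{-1/2}$ with equal probability if $p\mid q$. For $J\subseteq\{1,\ldots,6\}$ let $\psi_j=\overline{\chi_j}$ if $j\in J$, and $\psi_j=\chi_j$ otherwise. Set
\[
\cL_p^J=\prod_{j=0}^6L_p(\tfrac12,\psi_j),\qquad \cL_p=\cL_p^{\emptyset},\qquad \eta_j=\frac{\chi_j(-1)\tau(\chi_j)^2}{D_j},\qquad\eta_J=\prod_{j\in J}\eta_j.
\]

\begin{thm}\label{twisted}
Assume GRH and \eqref{distinct}. For positive integers $u,b\leq Q$ we have
\[
\big\langle\cL\,\lambda(u)\one_{b\mid q}\big\rangle=\frac1Q\sumflat_{b\mid q}W\Big(\frac qQ\Big)\frac{\varphi(q)}q\sum_J\eta_J\lim_{z\to\infty}\E_q\Big[\lambda(u)\prod_{p\leq z}\cL_p^J\Big]+O_\eps\big(uQ^{-1/36+\eps}\big).
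\]
\end{thm}

Let $M=M(f)$ be the mollifier defined in \eqref{mollifier}.

\begin{thm}\label{thm_ub}
Assume GRH. Then $\langle|\cL M|^2\rangle\ll1$.
\end{thm}

\begin{thm}\label{thm_lb}
Assume GRH and \eqref{distinct}. Then $|\langle\cL M\rangle|\gg1$ for all large $Q$.
\end{thm}

\subsection{Ideas of the proof}
The mollifier is a truncated Euler product, of the kind introduced by Lester and Radziwi\l\l\ \cite{LR}, and Theorem \ref{thm_ub} is proved by the method of Soundararajan \cite{So} and Harper \cite{Ha}. Such upper bounds were combined with a first moment to give positive proportions by David, Florea and Lal\'in \cite{DFL}, and with a mixed moment in \cite{BFM}. From \cite{BFM} we also take the observation that the mollifier suppresses the main terms in which characters have been swapped. We truncate the exact inverse of the Euler product, so that the surviving main terms are close to $1$ and small primes need no separate treatment.

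The main work is in Theorem \ref{twisted}. A product of an odd number of $L$-functions has a root number which varies with $f$. However, the factor $L(1/2,f)$ vanishes when $f$ is odd, so the root number may be replaced by $1$. We are left with Dirichlet polynomials of total length $Q^{7/2}$, far beyond the range of the Petersson formula at one level. That formula produces Kloosterman sums to moduli $cq$, essentially with $c\leq Q^{3/4}$. As in \cite{BCL}, we fix $c$ and regard the sum over $q$ as a sum of Kloosterman sums of level $c$. Each $c$ then contributes $Q^\eps$ on average, against a main term of size $Q$. With eight factors $c$ would run up to $Q$ and the saving would disappear.

Two difficulties arise from the characters. The variable $q$ lies in an arithmetic progression, and the twisted $L$-functions of certain Eisenstein series of level $cD$ have poles. We deal with both by writing the sum of Kloosterman sums as an inner product of Poincar\'e series on $\mathrm{SL}_2(\mathbb R)$, in the spirit of Deshouillers and Iwaniec \cite{DI} and of Grimmelt and Merikoski \cite{GM}. The progression becomes a weight in one of the two series. An amplifier shows that both series have very little mass on the troublesome Eisenstein series.

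Section \ref{section_ub} contains the definition of the mollifier and the proof of Theorem \ref{thm_ub}. Theorem \ref{twisted} is proved in Sections \ref{section_diag} and \ref{section_off}, and Theorem \ref{thm_lb} in Section \ref{section_lb}. We deduce Theorems \ref{mainthm} and \ref{rankthm} in Section \ref{section_final}. The estimate for sums of Kloosterman sums is proved in the appendix.

\subsection{Notation}
Implied constants may depend on $k$, $W$, the characters, the constant $\delta$ of Section \ref{section_ub}, and the small number $\eps>0$. The parameter $Q$ is large in terms of all of these. The letter $C$ denotes an absolute constant, not always the same one. We write $e(x)=e^{2\pi ix}$, and $\tau(\chi)$ for the Gauss sum. The Kloosterman sum $S(h,n;m)$ satisfies Weil's bound $S(h,n;m)\ll(h,n,m)^{1/2}m^{1/2+\eps}$. We fix a smooth $V$ supported in $[1/2,2]$ with $\sum_XV(x/X)=1$ for $x>0$, where $X$ runs over the integral powers of $2$.

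\section{Upper bounds for mollified moments}\label{section_ub}

\subsection{The Petersson formula}
The next lemma is \cite[Propositions 2.1 and 2.8]{ILS}, with the diagonal term evaluated.

\begin{lem}\label{petersson}
Let $q$ be square-free and $(n,q^2)\mid q$. Then
\begin{align*}
\sum_{f\in H_k^*(q)}\omega_f\lambda_f(n)&=\frac{\varphi(q)}q\one_{n=1}\\
&\quad+2\pi i^k\sum_{LN=q}\frac{\mu(L)}L\prod_{p\mid(n,L)}\frac1{p+1}\sum_{d\mid L^\infty}\frac1d\sum_{N\mid m}\frac{S(d^2,n;m)}mJ_{k-1}\Big(\frac{4\pi d\sqrt n}m\Big).
\end{align*}
\end{lem}

A polynomial $\Psi=\sum_nh(n)\prod_p\lambda(p)^{\ord_pn}$, whose coefficients may depend on $q$, has \emph{length} $\max\{n:h(n)\neq0\}$ and \emph{norm} $\sum|h(n)|$. We call it \emph{short} if its length is at most $Q^{1/10}$ and its norm is at most $Q^{1/4}$.

\begin{lem}\label{transfer}
If $q\in[Q/2,Q]$ is square-free and $\Psi$ is short, then
\[
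\sum_{f\in H_k^*(q)}\omega_f\Psi(f)=\frac{\varphi(q)}q\E_q\Psi+O(Q^{-1/2}).
\]
\end{lem}

\begin{proof}
Use the Hecke relations, and $\lambda(p)^2=1/p$ for $p\mid q$. The monomial indexed by $n$ becomes a combination of the $\lambda(n')$ with $n'\mid n$ and $(n',q^2)\mid q$, with coefficients of total size at most $2^{\Omega(n)}\leq n$. For these $n'$ we have $\E_q\lambda(n')=\one_{n'=1}$. By Weil's bound and $J_{k-1}(x)\ll x^{1/2+2\eps}$, the second term in Lemma \ref{petersson} is $O(n'q^{-1+\eps})$. The total error is $O(Q^{1/4+1/5-1+\eps})$.
\end{proof}

\subsection{Defining the mollifier}
Let $\delta>0$ be a sufficiently small absolute constant, and let $K$ be the least integer with $Q^{\delta e^{-K}}\leq\log Q$. For $0\leq i\leq K$ put
\[
\beta_i=\delta e^{i-K},\qquad x_i=Q^{\beta_i},\qquad\ell_i=\lceil\beta_i^{-3/4}\rceil.
\]
Thus $(\log Q)^{1/e}<x_0\leq\log Q$. Let $I_0=(1,x_0]$ and $I_i=(x_{i-1},x_i]$, and let $S_i=\sum_{p\in I_i}1/p$. Then $S_0\leq\log\log Q$ and $S_i\leq2$ for $i\geq1$. Let $M_i$ be the sum of the coefficients of $1,z,\ldots,z^{\ell_i}$ in
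\[
Z_i(z)=\prod_{p\in I_i}\prod_{j=0}^6\Big(1-\frac{z\lambda(p)\chi_j(p)}{\sqrt p}+\frac{z^2\one_{p\nmid q}\chi_j(p)^2}p\Big),
\]
and define
\begin{equation}\label{mollifier}
M=\prod_{i=0}^KM_i.
\end{equation}
The polynomial $M_i$ has length at most $x_i^{\ell_i}$. Its norm is at most
\[
x_i^{\ell_i}\prod_{p\in I_i}\big(1+2x_i^{-1}p^{-1/2}\big)^7\leq x_i^{2\ell_i}.
\]
Since $\sum_i\beta_i\ell_i\leq10\delta^{1/4}$, we may take $\delta$ so small that
\begin{equation}\label{deltasmall}
U:=\prod_{i=0}^Kx_i^{\ell_i}\leq Q^{1/1000}\qquad\text{and}\qquad\sum_{i=0}^Ke^{-\ell_i/2}\leq\frac1{1000}.
\end{equation}
By decreasing $\delta$ we can also make all the ratios $\ell_i/S_i$ larger than any given constant.

\subsection{Some key lemmas}
Write $\xi=\chi_0+\cdots+\chi_6$, and
\[
\cL_{I_i}=\prod_{p\in I_i}\cL_p=Z_i(1)^{-1},\qquad P_i=\sum_{p\in I_i}\frac{\lambda(p)\xi(p)}{\sqrt p}.
\]

\begin{lem}\label{approx}
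Both for newforms and in the random model, we have
\[
|\cL_{I_i}M_i-1|\leq\exp(-\ell_i+4|P_i|+CS_i)\qquad\text{and}\qquad|M_i|\leq2\exp(3|P_i|+CS_i).
\]
\end{lem}

\begin{proof}
Deligne's bound and the inequality $|1+w|\leq\exp(\Re w+|w|^2/2)$ show that $|Z_i(z)|\leq\exp(e|P_i|+CS_i)$ for $|z|\leq e$. By Cauchy's estimate,
\[
|M_i-Z_i(1)|\leq\exp(-\ell_i+e|P_i|+CS_i).
\]
Also $\log\cL_p=\lambda(p)\xi(p)p^{-1/2}+O(1/p)$, so $|\cL_{I_i}|\leq\exp(|P_i|+CS_i)$. Both claims follow.
\end{proof}

Let $w_j(n)=n^{-1/\log x_j}\max(0,1-\log n/\log x_j)$, so that $0\leq1-w_j(n)\leq2\log n/\log x_j$. For $i\leq j$ put
\[
P_{i,j}=\frac{\beta_j}{\beta_i}\sum_{p\in I_i}\frac{\lambda(p)\Re\xi(p)}{\sqrt p}\big(w_j(p)-1\big).
\]

\begin{lem}\label{lem_log}
Assume GRH. For every $f$ in the average $\langle\cdot\rangle$ and $0\leq j\leq K$,
\[
\log|\cL(f)|\leq\sum_{i\leq j}\Big(\log|\cL_{I_i}|+\frac{\beta_i}{\beta_j}P_{i,j}\Big)+\frac C{\beta_j}.
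\]
\end{lem}

\begin{proof}
Let $\alpha_p,\alpha_p'$ be the Satake parameters of $f$. Applying \cite[Theorem 2.1]{Ch} to each of the seven factors gives
\[
\log|\cL(f)|\leq\Re\sum_{p\leq x_j}\sum_{\nu\geq1}\frac{(\alpha_p^\nu+\alpha_p'^{\,\nu})\xi(p^\nu)}{\nu p^{\nu/2}}w_j(p^\nu)+C\frac{\log Q}{\log x_j}.
\]
With $w_j$ replaced by $1$, the first term becomes $\sum_{i\leq j}\log|\cL_{I_i}|$. The effect of this replacement on the terms with $\nu=1$ is recorded by the $P_{i,j}$. Its effect on the other terms is $\ll\sum_{p\leq x_j}\log p/(p\log x_j)\ll1$.
\end{proof}

Each of $P_i$ and $P_{i,j}$ has the form $P=\sum_{p\in I_i}a_p\lambda(p)p^{-1/2}$ with $|a_p|\leq14$. In the random model the $\lambda(p)$ are independent, centred and bounded. Hence Hoeffding's inequality gives
\begin{equation}\label{hoeffding}
\E_qe^{t|P|}\leq4e^{Ct^2S_i}\quad(t\geq0),\qquad\E_q|P|^{2s}\leq(CsS_i)^s\quad(s\in\mathbb N).
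\end{equation}

\subsection{Proof of Theorem \ref{thm_ub}}
Let $\mathcal T_i$ be the set of $f$ for which $|P_i|\leq\ell_i/10$, and $|P_{i,j}|\leq\ell_i/10$ for all $i\leq j\leq K$. Every $f$ lies in $\mathcal T_0$, because these sums are then $O(\sqrt{\log Q})$ while $\ell_0\geq(\log Q/\log\log Q)^{3/4}$.

Let $i\geq1$ and $s=\lfloor1/(20\beta_i)\rfloor$. The polynomials $|P_i|^{2s}$ and $|P_{i,j}|^{2s}$ are short. By Markov's inequality, Lemma \ref{transfer} and \eqref{hoeffding},
\begin{equation}\label{badset}
\langle\one_{f\notin\mathcal T_i}\rangle\ll(K-i+2)\big((C\beta_i^{1/2})^s+Q^{-1/2}\big)\ll\frac1{\beta_i}\exp\Big(-\frac{\log(1/\beta_i)}{100\beta_i}\Big).
\end{equation}
To absorb $Q^{-1/2}$ we used $1/\beta_i\leq\log Q\leq x_i^e$. The polynomial $\prod_{i>j}|M_i|^4$ is also short, by \eqref{deltasmall}. So Lemmas \ref{transfer} and \ref{approx} and \eqref{hoeffding} give, for $j\geq0$,
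\begin{equation}\label{Mtail}
\Big\langle\prod_{i>j}|M_i|^4\Big\rangle\ll e^{C(K-j)}\leq\beta_j^{-C}.
\end{equation}

Suppose that $f\in\mathcal T_0\cap\cdots\cap\mathcal T_j$. Then $|\cL_{I_i}M_i|\leq1+e^{-\ell_i/2}$ for $i\leq j$, by Lemma \ref{approx}. Moreover $\sum_{i\leq j}\beta_i|P_{i,j}|\leq\sum_i\beta_i\ell_i\leq1$. Thus Lemma \ref{lem_log} gives
\[
|\cL M|\leq e^{C/\beta_j}\prod_{i>j}|M_i|.
\]
We sort the forms according to the largest such $j$. By Cauchy--Schwarz, \eqref{badset} and \eqref{Mtail},
\[
\langle|\cL M|^2\rangle\ll e^{C/\delta}+\sum_{0\leq j<K}\beta_j^{-C}\exp\Big(\frac C{\beta_j}-\frac{\log(1/\beta_{j+1})}{200\beta_{j+1}}\Big).
\]
Since $\beta_j=\delta e^{j-K}$, the sum is bounded independently of $K$. \qed

\section{Proof of Theorem \ref{twisted} - Initial manipulations}\label{section_diag}

We may assume that $b$ is square-free, as otherwise there is nothing to prove.

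\subsection{An approximate functional equation}
Let $\epsilon_f=\pm1$ be the root number of $f\in H_k^*(q)$. When $(q,D_j)=1$, the function $L(s,f\otimes\chi_j)$ has conductor $qD_j^2$ and root number $\epsilon_f\chi_j(q)\tau(\chi_j)^2/D_j$, by \cite[Proposition 14.20]{IK}. For $q\equiv-1\pmod D$ this root number is $\epsilon_f\eta_j$. Note that $\eta_j=1$ when $\chi_j$ is real.

For $\bs=(s_1,\ldots,s_6)$ we always put $s_0=s_1$, and we define
\[
\kappa(\bs)=s_1+\frac{s_2+\cdots+s_6}2,\qquad\gamma_j(s)=\Big(\frac{D_j}{2\pi}\Big)^s\frac{\Gamma(k/2+s)}{\Gamma(k/2)},\qquad H(\bs)=\frac{\prod_{j=0}^6\gamma_j(s_j)}{(2\pi i)^6s_1\cdots s_6}.
\]
The notation $\int_{(\sigma)}$ means that every variable runs over the line with real part $\sigma$.

\begin{lem}\label{afe}
For $q\equiv-1\pmod D$ and every $f\in H_k^*(q)$,
\[
\cL(f)=\sum_J\eta_J\int_{(3)}\prod_{j=0}^6L(\tfrac12+s_j,f\otimes\psi_j)\,q^{\kappa(\bs)}H(\bs)\,d\bs.
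\]
\end{lem}

\begin{proof}
The functional equation and Cauchy's theorem give
\begin{equation}\label{single}
L(\tfrac12,f\otimes\chi_j)=\frac1{2\pi i}\int_{(3)}\Big(L(\tfrac12+s,f\otimes\chi_j)+\epsilon_f\eta_jL(\tfrac12+s,f\otimes\overline{\chi_j})\Big)q^{s/2}\gamma_j(s)\frac{ds}s.
\end{equation}
In the same way, since $\epsilon_f^2=1$, the product $L(\frac12,f)L(\frac12,f\otimes\chi_1)$ equals
\begin{equation}\label{pair}
\frac1{2\pi i}\int_{(3)}L(\tfrac12+s,f)\Big(L(\tfrac12+s,f\otimes\chi_1)+\eta_1L(\tfrac12+s,f\otimes\overline{\chi_1})\Big)q^s\gamma_0(s)\gamma_1(s)\frac{ds}s.
\end{equation}
Multiply \eqref{pair} by \eqref{single} for $2\leq j\leq6$. If $\epsilon_f=-1$ then \eqref{pair} is zero, so the product is unchanged when $\epsilon_f$ is replaced by $1$.
\end{proof}

From now on we fix $J$. By \eqref{distinct}, the $\psi_j$ are distinct, and $\psi_i\psi_j$ is non-principal for $i\neq j$.

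\subsection{Separating the diagonal and off-diagonal terms}
Let $p$ be prime, and let $\Re s_j\geq\sigma\geq0$ for all $j$. Put $z_j=\psi_j(p)p^{-1/2-s_j}$ and $w=\ord_pu$. We have
\begin{equation}\label{localproduct}
\lambda(p^w)\prod_{j=0}^6L_p(\tfrac12+s_j,\psi_j)=\lambda(p^w)\sum_{\nu_0,\ldots,\nu_6\geq0}\prod_{j=0}^6z_j^{\nu_j}\lambda(p^{\nu_j}).
\end{equation}
If $p\nmid q$, the Hecke relations turn this into $\sum_{\nu\geq0}c_p(\nu)\lambda(p^\nu)$. If $p\mid q$, then $\lambda(p^\nu)=\lambda(p)^\nu$ and $\lambda(p)^2=1/p$, and we obtain $\sum_{\nu\geq0}c_p^*(\nu)\lambda(p^\nu)$ with $c_p^*(\nu)=0$ for $\nu\geq2$. The coefficients $c_p(\nu)$ and $c_p^*(\nu)$ are holomorphic in $\bs$ and independent of $f$ and $q$.

In both cases $\lambda(p^w)\prod_j\lambda(p^{\nu_j})$ is a combination of the $\lambda(p^\nu)$ with $\nu\leq w+\sum\nu_j$, with coefficients of total size at most $\prod(\nu_j+1)$. It follows that
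\begin{equation}\label{cbound}
c_p(\nu),\ c_p^*(\nu)\ll(\nu+1)^{13}p^{-(1/2+\sigma)\max(\nu-w,0)},
\end{equation}
and that
\begin{equation}\label{czero}
c_p(0),\ c_p^*(0)=1+O(p^{-1-2\sigma})\qquad(p\nmid u).
\end{equation}
For $\sigma>0$ put $C_q(n;\bs)=\prod_{p\nmid q}c_p(\ord_pn)\prod_{p\mid q}c_p^*(\ord_pn)$. On the lines $\Re s_j=3$ we then have
\[
\lambda(u)\prod_{j=0}^6L(\tfrac12+s_j,f\otimes\psi_j)=\sum_{n\geq1}C_q(n;\bs)\lambda(n),
\]
and only integers $n$ with $(n,q^2)\mid q$ occur. By Lemma \ref{petersson}, the contribution of $J$ to $Q\langle\cL\lambda(u)\one_{b\mid q}\rangle$ is $\eta_J(I_D+2\pi i^kI_{OD})$. Here
\[
I_D=\sumflat_{b\mid q}W\Big(\frac qQ\Big)\frac{\varphi(q)}q\int_{(3)}C_q(1;\bs)q^{\kappa(\bs)}H(\bs)\,d\bs,
\]
and $I_{OD}$ is the sum of Kloosterman sums written out in \eqref{IOD}.

\subsection{The diagonal terms}
The function $C_q(1;\bs)$ is the product over $p$ of the expectations of \eqref{localproduct}. In the region $\Re s_j\geq-1/10$, each of these is holomorphic and $O(w+1)$. For $p\nmid qu$ it equals
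\begin{equation}\label{localmean}
1+\sum_{0\leq i<j\leq6}z_iz_j+O(p^{-6/5}).
\end{equation}
Hence, in this region, $C_q(1;\bs)$ is $\prod_{i<j}L(1+s_i+s_j,\psi_i\psi_j)$ times a holomorphic function of size $O(Q^\eps)$. These Dirichlet $L$-functions are entire and grow polynomially, while $H$ decays exponentially.

We move all the contours to $\Re s_j=\eps$, and then one at a time to $\Re s_j=-1/10$, continuing each time with the residue at $s_j=0$. Every shifted integral is $O(Q^{-1/20+O(\eps)})$. The last residue is $C_q(1;\mathbf 0)$. Since the Euler products of the $L(1,\psi_i\psi_j)$ converge, we obtain
\begin{equation}\label{diagonal}
I_D=\sumflat_{b\mid q}W\Big(\frac qQ\Big)\frac{\varphi(q)}q\lim_{z\to\infty}\E_q\Big[\lambda(u)\prod_{p\leq z}\cL_p^J\Big]+O\big(Q^{19/20+O(\eps)}\big).
\end{equation}

\section{Proof of Theorem \ref{twisted} - The off-diagonal terms}\label{section_off}

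It remains to show that
\begin{equation}\label{goal}
I_{OD}\ll uQ^{35/36+O(\eps)}.
\end{equation}

\subsection{Auxiliary results}
Let $r\geq1$, and let $\psi$ be a Dirichlet character modulo $D$ or modulo $1$. Let $\mathcal S(r,\psi)$ be the set of pairs $(\lambda,t)$ of the following two types.
\begin{enumerate}
\item[(a)] The sequence $\lambda$ consists of the Hecke eigenvalues of a holomorphic or Maass newform of level dividing $rD$, and $t$ is its spectral parameter. For a holomorphic form of weight $k'$ we put $t=i(k'-1)/2$.
\item[(b)] We have $\lambda(n)=\sum_{n_1n_2=n}\xi_1(n_1)\xi_2(n_2)(n_1/n_2)^{it}$, where $t$ is real and $\xi_1,\xi_2$ are primitive characters of conductors dividing $rD$.
\end{enumerate}
The nebentypus in (a), and $\xi_1\xi_2$ in (b), are required to agree with $\psi$ on integers co-prime to $rD$. We call a pair \emph{special} if it is of type (b), the conductors of $\xi_1$ and $\xi_2$ divide $D$, and $|t|\leq Q^\eps$.

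The following proposition is proved in the appendix.

\begin{prop}\label{kloosterman}
Assume GRH. Let $r,h,n_0$ be positive integers and $X>0$, with $r,h,n_0,X,X^{-1}\leq Q^{O(1)}$. Let $y\in\mathbb R$ and $\Phi(x)=J_{k-1}(4\pi x)V(x/X)x^{iy}$. Let $\alpha(n)$ be supported on integers co-prime to $rDn_0$, with $\sum n|\alpha(n)|<\infty$. Suppose that, for all $(\lambda,t)\in\mathcal S(r,\psi)$,
\begin{equation}\label{hypothesis}
\Big|\sum_n\alpha(n)\lambda(n)\Big|\leq\begin{cases}BQ^{3/4}&\text{if }(\lambda,t)\text{ is special},\\ B(1+|t|)^\eps&\text{otherwise}.\end{cases}
\end{equation}
Then, with $X_0=\min(1,X)$,
\begin{align*}
&\sum_n\alpha(n)\sum_{\substack{m\geq1\\ r\mid m}}\psi\Big(\frac mr\Big)\frac{S(h,n_0n;m)}m\Phi\Big(\frac{\sqrt{hn_0n}}m\Big)\\
&\qquad\ll BQ^{O(\eps)}(1+|y|)^{10}\bigg(X_0+\sqrt{hn_0}\Big(\frac{X_0}{Q^{3/4}}+\frac{Q^{3/4}}r\Big)\bigg).
\end{align*}
\end{prop}

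The next lemma verifies \eqref{hypothesis} for the sequences that we shall meet.

\begin{lem}\label{lindelof}
Assume GRH. Let $R\leq Q^{O(1)}$ be a multiple of $rDu$, and let $y\in\mathbb R$. Let $\mathcal K(\bs)$ be holomorphic for $\Re s_j>0$, and suppose that
\[
\mathcal K(\bs)\ll Q^{\Re\kappa(\bs)}\exp\Big(-\sum_{j=1}^6|\Im s_j|\Big)\qquad(\eps\leq\Re s_j\leq3).
\]
Then the sequence
\[
\alpha(n)=\one_{(n,R)=1}\,n^{iy}\int_{(3)}\mathcal K(\bs)\prod_{p\nmid R}c_p(\ord_pn)\,d\bs
\]
satisfies $\sum n|\alpha(n)|<\infty$, and \eqref{hypothesis} holds with $B\ll Q^{O(\eps)}(1+|y|)^{11/\eps}$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{cbound} and \eqref{czero}. For $(\lambda,t)\in\mathcal S(r,\psi)$ we have $|\lambda(p^\nu)|\leq(\nu+1)p^{7\nu/64}$, by \cite{KS}. Therefore
\begin{equation}\label{dualseries}
\sum_n\alpha(n)\lambda(n)=\int_{(3)}\mathcal K(\bs)\prod_{p\nmid R}\Big(\sum_{\nu\geq0}c_p(\nu)\lambda(p^\nu)p^{i\nu y}\Big)\,d\bs\ll Q^{11}.
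\end{equation}
This suffices if $|y|>Q^\eps/4$, so assume that $|y|\leq Q^\eps/4$.

Let $p\nmid R$ and $\Re s_j\geq\eps$. From \eqref{localproduct},
\[
c_p(1)=\sum_jz_j+O(p^{-3/2}),\qquad c_p(2)=\sum_{i\leq j}z_iz_j+O(p^{-3/2}).
\]
So the Euler factor in \eqref{dualseries} is
\[
1+\lambda(p)p^{iy}\sum_jz_j+\lambda(p^2)p^{2iy}\sum_{i\leq j}z_iz_j+O(p^{-1-2\eps}+p^{-75/64}).
\]
Since $\lambda(p)^2=\lambda(p^2)+\psi(p)$, the same expansion holds for the Euler factor of
\[
\prod_{j=0}^6L(\tfrac12+s_j-iy,\lambda\otimes\psi_j).
\]
Here $L(s,\lambda\otimes\psi_j)$ is the $L$-function of the twisted newform in case (a), and is $L(s-it,\xi_1\psi_j)L(s+it,\xi_2\psi_j)$ in case (b). Hence the Euler product in \eqref{dualseries} is this product of $L$-functions times a function which is holomorphic and $O(Q^\eps)$ for $\Re s_j\geq\eps$.

Under GRH the product of $L$-functions is $\ll(Q(1+|t|)(1+|\bs|))^\eps$ in this region, at distance at least $\eps$ from any pole. This is Littlewood's deduction of the Lindel\"of bound from the Borel--Carath\'eodory and three circles theorems, which does not require the Ramanujan conjecture. The $j$th factor has a pole only in case (b), and only if $\xi_1\psi_j$ or $\xi_2\psi_j$ is principal. In that event both conductors divide $D$, and the poles are among $s_j=\frac12+iy\pm it$.

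We truncate the integrals at $|\Im s_j|=Q^\eps/4$. The error in doing so, and the horizontal segments in the contour shifts below, are negligible by the decay of $\mathcal K$. If $(\lambda,t)$ is not special, then any pole has $|\Im s_j|\geq3Q^\eps/4$. We move every contour to $\Re s_j=\eps$ and obtain the bound $Q^{O(\eps)}(1+|t|)^\eps$.

If $(\lambda,t)$ is special, then at most two of the seven factors have poles, because the $\psi_j$ are distinct. We move the variables occurring in these factors to real part $\frac12+\eps$, and the others to real part $\eps$. There $\Re\kappa(\bs)\leq\frac12+\frac14+O(\eps)$, which gives the bound $Q^{3/4+O(\eps)}$.
\end{proof}

\subsection{Removing the arithmetic conditions on the level}
Fix a square-free $L$. For all positive integers $N$ and $n$ put
\[
G(N,n)=\mu^2(LN)\one_{b\mid LN}\,C_{LN}(n;\bs)\prod_{p\mid(n,L)}\frac1{p+1}.
\]
This factors as $\prod_pG_p(\ord_pN,\ord_pn)$. We have $G_p(i,\nu)=0$ for $i\geq2$. If $p\nmid Lb$, then $G_p(0,\nu)=c_p(\nu)$ and $G_p(1,\nu)=c_p^*(\nu)$. Put $g_p(0,\nu)=G_p(0,\nu)$, and $g_p(i,\nu)=G_p(i,\nu)-G_p(i-1,\nu)$ for $i\geq1$. Then
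\[
G(N,n)=\sum_{a\mid N}g(a,n),\qquad g(a,n)=\prod_pg_p(\ord_pa,\ord_pn).
\]
Only cube-free $a$ occur, and every $g_p(i,\nu)$ satisfies the bound \eqref{cbound}. Writing $q=LN$, we have
\begin{align}\label{IOD}
I_{OD}&=\sum_{L\leq Q}\frac{\mu(L)}L\sum_{d\mid L^\infty}\frac1d\sum_{a\leq Q}\sum_{\substack{a\mid N\\ LN\equiv-1\ (\mathrm{mod}\ D)}}W\Big(\frac qQ\Big)\\
&\qquad\times\sum_{n\geq1}\int_{(3)}g(a,n)q^{\kappa(\bs)}H(\bs)\,d\bs\sum_{c\geq1}\frac{S(d^2,n;cN)}{cN}J_{k-1}(4\pi x),\nonumber
\end{align}
where
\begin{equation}\label{xdef}
x=\frac{d\sqrt n}{cN}=\frac{Ld\sqrt n}{cq}.
\end{equation}
We insert the partition of unity $\sum_XV(x/X)=1$.

By \eqref{cbound} and \eqref{czero}, on the lines $\Re s_j=\sigma\geq1$ we have
\begin{equation}\label{gbound}
g(a,n)q^{\kappa(\bs)}\ll_\sigma(Qn)^\eps(u/n)^{1/2+\sigma}Q^{7\sigma/2}.
\end{equation}
Weil's bound and $J_{k-1}(x)\ll x^{3/4}$ show that the summand of the sum over $c$ is $\ll nd^{3/4}(cN)^{-6/5}$. Taking $\sigma=3$, we see that \eqref{IOD} converges absolutely, and that there is an absolute constant $A$ for which the terms with
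\begin{equation}\label{huge}
\max(c,d,n,X,X^{-1})>Q^A
\end{equation}
contribute $O(1)$ in absolute value. Taking $\sigma$ large, we see that the same is true of the terms with $n>uQ^{7/2+\eps}$. We are therefore free to discard any of these terms.

We shall apply Proposition \ref{kloosterman} with $h=d^2$, and with either $r=N$ or $r=ac$. In both cases $a\mid r$. Put $R=rDLub$, and factor $n=n_0n_1$ with $n_0\mid R^\infty$ and $(n_1,R)=1$. Then
\[
g(a,n)=g_R(n_0;\bs)\prod_{p\nmid R}c_p(\ord_pn_1),\qquad g_R(n_0;\bs)=\prod_{p\mid R}g_p(\ord_pa,\ord_pn_0).
\]
We keep only $d,n_0,X,X^{-1}\leq Q^A$, and leave $n_1$ unrestricted. Given $L$ and $R$, there are $O(Q^\eps)$ possibilities for $d$, $n_0$ and $X$.

Let $g^*(n_0)$ be the supremum of $|g_R(n_0;\bs)|$ over $\Re s_j\geq0$, and write $a=a_1a_2^2$ with $a_1a_2$ square-free. We claim that
\begin{equation}\label{gsums}
\sum_{n_0}g^*(n_0)\sqrt{n_0}\ll Q^{O(\eps)}\sqrt u,\qquad\sum_{n_0}g^*(n_0)\ll Q^{O(\eps)}\Big(\frac{(a_1,Lub)}{a_1}\Big)^{1/2}.
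\end{equation}
The first bound holds because \eqref{cbound} gives $g^*(n_0)\ll Q^\eps\sqrt{u/n_0}$. For the second, each $p\mid R$ contributes a factor $O((1+\ord_pu)^{14})$. If $p\mid a_1$ and $p\nmid Lub$, then $g_p(1,\nu)=c_p^*(\nu)-c_p(\nu)$, and the factor is $O(p^{-1/2})$ by \eqref{cbound} and \eqref{czero}.

Let $Y=Q^{1/9}$. We split \eqref{IOD} according to the size of $aLd$.

\subsection{The terms with $aLd>Y$}
Here we fix $N$, which takes at most $Q/(aL)$ values, all of them at least $Q/(2L)$. We apply Proposition \ref{kloosterman} to the sums over $n_1$ and $m=cN$, with $r=N$, $y=0$, and $\psi$ the character modulo $1$. Lemma \ref{lindelof} applies to $\mathcal K(\bs)=g_R(n_0;\bs)q^{\kappa(\bs)}H(\bs)/g^*(n_0)$, so we may take $B\ll Q^{O(\eps)}g^*(n_0)$. These terms therefore contribute
\[
\ll Q^{O(\eps)}\sum_{aLd>Y}\frac1{Ld}\sum_N\sum_{n_0}g^*(n_0)\big(1+d\sqrt{n_0}\,LQ^{-1/4}\big).
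\]
By \eqref{gsums}, the second term in the bracket contributes
\[
\ll\sqrt u\,Q^{3/4+O(\eps)}\sum_{a,L\leq Q}\frac1{aL}\ll\sqrt u\,Q^{3/4+O(\eps)}.
\]
In the first term we insert the factor $(aLd/Y)^{1/4}\geq1$. Its contribution is then
\[
\ll\frac{Q^{1+O(\eps)}}{Y^{1/4}}\sum_{L\leq Q}\sum_{d\mid L^\infty}\sum_{a_1,a_2\geq1}\frac{(a_1,Lub)^{1/2}}{L^{7/4}d^{3/4}a_1^{5/4}a_2^{3/2}}\ll Q^{35/36+O(\eps)}.
\]

\subsection{The terms with $aLd\leq Y$}
Here we fix $c\leq Q^A$ and sum over the level. By \eqref{xdef}, the terms with
\[
X>\frac{c_0}c,\qquad c_0=4Ld\sqrt u\,Q^{3/4+\eps},
\]
all have $n>uQ^{7/2+\eps}$, and we discard them.

Put $r=ac$ and $m=cN$, so that $m$ runs over the multiples of $r$. We detect the congruence in \eqref{IOD} by
\[
\one_{LN\equiv-1\ (\mathrm{mod}\ D)}=\frac1{\varphi(D)}\sum_{\psi\ (\mathrm{mod}\ D)}\psi(-La)\psi\Big(\frac mr\Big).
\]
If $\widetilde W$ is the Mellin transform of $W$, then
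\[
W\Big(\frac qQ\Big)q^{\kappa(\bs)}=\frac{Q^{\kappa(\bs)}}{2\pi}\int_{-\infty}^\infty\widetilde W(\kappa(\bs)+iy)\Big(\frac qQ\Big)^{-iy}dy.
\]
By \eqref{xdef}, $(q/Q)^{-iy}$ is $x^{iy}n_1^{-iy/2}$ times a factor of modulus $1$ which is independent of $m$ and $n_1$.

For each $y$ we now have a sum of the type in Proposition \ref{kloosterman}. The sequence is that of Lemma \ref{lindelof}, with $-y/2$ in place of $y$ and with the kernel
\[
g_R(n_0;\bs)\,Q^{\kappa(\bs)}\,\widetilde W(\kappa(\bs)+iy)\,H(\bs).
\]
By Stirling's formula and the rapid decay of $\widetilde W$, this kernel satisfies the bound required in that lemma with an extra factor $g^*(n_0)(1+|y|)^{-E}$, for any fixed $E$. So the integral over $y$ converges. Using the first bound in \eqref{gsums}, we find that these terms contribute
\begin{align*}
&\ll Q^{O(\eps)}\sum_{aLd\leq Y}\frac1{Ld}\sum_{c\leq Q^A}d\sqrt u\Big(\frac{c_0}c+\frac{Q^{3/4}}c\Big)\\
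&\ll uQ^{3/4+O(\eps)}\sum_{aLd\leq Y}d\ll uY^2Q^{3/4+O(\eps)}=uQ^{35/36+O(\eps)}.
\end{align*}
This proves \eqref{goal}. Together with \eqref{diagonal} it gives Theorem \ref{twisted}. \qed

\section{The lower bound for the mollified moment}\label{section_lb}

We now prove Theorem \ref{thm_lb}. For $\nu\geq1$ we have
\[
\lambda(p)\lambda(p^\nu)=\lambda(p^{\nu+1})+(1-\one_{p\mid q})\lambda(p^{\nu-1}).
\]
Using this repeatedly, we write $M$ as a combination of the functions $\lambda(u)\one_{b\mid q}$ with $u,b\leq U$. The coefficients are independent of $f$ and $q$. Their total size is at most $U^4$, since each factor $\lambda(p)$ or $\one_{p\nmid q}$ in a monomial multiplies the total by at most $3\leq p^2$. By Theorem \ref{twisted}, \eqref{deltasmall} and independence,
\begin{equation}\label{mollified}
\langle\cL M\rangle=\frac1Q\sumflat_qW\Big(\frac qQ\Big)\frac{\varphi(q)}q\sum_J\eta_JT_J(q)+o(1),
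\end{equation}
where, with $\cL_{I_i}^J=\prod_{p\in I_i}\cL_p^J$,
\[
T_J(q)=\prod_{i=0}^K\E_q\big[\cL_{I_i}^JM_i\big]\prod_{p>x_K}\E_q\cL_p^J.
\]

The product over $p>x_K$ is $1+o(1)$, uniformly in $q$. Indeed, for $p\nmid q$ we may use \eqref{localmean} and the convergence of $\sum_p\psi_i\psi_j(p)/p$. At most $1/\delta$ primes $p>x_K$ divide $q$, and each of them gives a factor $1+O(1/p)$.

Since $\lambda(p)$ is real, we have $|\cL_p^J|=|\cL_p|$. So Lemma \ref{approx} and \eqref{hoeffding} give
\[
\Big|\E_q\big[\cL_{I_i}^JM_i\big]-\E_q\big[\cL_{I_i}^J/\cL_{I_i}\big]\Big|\leq\E_q|\cL_{I_i}M_i-1|\leq4e^{-\ell_i+CS_i}\leq e^{-\ell_i/2}.
\]
The second expectation on the left has modulus at most $1$. It follows from \eqref{deltasmall} that
\begin{equation}\label{TJ}
|T_J(q)-E_J(q)|\leq\frac1{500},\qquad\text{where}\quad E_J(q)=\prod_{p\leq x_K}\E_q\big[\cL_p^J/\cL_p\big].
\end{equation}

If $\chi_j$ is real for every $j\in J$, then $E_J(q)=1$ and $\eta_J=1$. This includes the case $J=\emptyset$.

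\begin{lem}\label{swaps}
If $\chi_j$ is not real for some $j\in J$, then $E_J(q)=o(1)$ uniformly in $q$.
\end{lem}

\begin{proof}
Put $t_J(n)=2\sum_{j\in J}\Im\chi_j(n)$. We have $\cL_p^J/\cL_p=e^{i\theta_p}$, where $\theta_p=-\lambda(p)t_J(p)p^{-1/2}+O(1/p)$ is real. Let $\theta_p'$ be an independent copy of $\theta_p$. For $p\nmid q$,
\[
|\E_qe^{i\theta_p}|^2=\E_q\cos(\theta_p-\theta_p')=1-\frac{t_J(p)^2}p+O(p^{-3/2}).
\]
By \eqref{distinct} and the linear independence of characters, $t_J$ is non-zero on some reduced residue class modulo $D$. Hence $\sum_{p\leq x_K}t_J(p)^2/p\gg\log\log Q$. The primes dividing $q$ contribute $O(\log\log\log Q)$ to this sum. As every factor of $E_J(q)$ has modulus at most $1$, the lemma follows.
\end{proof}

There are $64$ sets $J$. So \eqref{TJ} and Lemma \ref{swaps} show that $\Re\sum_J\eta_JT_J(q)\geq1/2$ for every $q$ in \eqref{mollified}. Since the sum of $W(q/Q)\varphi(q)/q$ over these $q$ is $\gg Q$, Theorem \ref{thm_lb} follows. \qed

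\section{The proof of Theorems \ref{mainthm} and \ref{rankthm}}\label{section_final}

We begin with Theorem \ref{mainthm}. The values $L(\frac12,f\otimes\chi)$ and $L(\frac12,f\otimes\overline\chi)$ are complex conjugates. We may therefore discard trivial, repeated and conjugate characters and put new ones in their place. This replaces $D$ by a multiple, and allows us to assume \eqref{distinct}.

Let $\mathcal N$ be the set of forms counted in the theorem. By Cauchy--Schwarz and Theorems \ref{thm_ub} and \ref{thm_lb},
\[
\langle\one_{\mathcal N}\rangle\geq\frac{|\langle\cL M\rangle|^2}{\langle|\cL M|^2\rangle}\gg1.
\]
A second application of Cauchy--Schwarz gives
\[
\langle\one_{\mathcal N}\rangle^2\ll\frac{|\mathcal N|}{Q^2}\big\langle L(1,\sym^2f)^{-1}\big\rangle,
\]
so it is enough to show that the last average is bounded.

Under GRH we have $\sum_{p\leq x}\lambda(p^2)\log p\ll\sqrt x\log^2(qx)$, by \cite[Theorem 5.15]{IK}. Hence
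\[
L(1,\sym^2f)^{-1}\ll e^{P},\qquad P=-\sum_{p\leq(\log Q)^4}\frac{\lambda(p^2)}p.
\]
Both for newforms and in the random model, $P\ll\log\log\log Q$. Thus $e^P=\sum_{n\leq\log\log Q}P^n/n!+O(1)$, and this polynomial is short. Also $\E_qe^P\ll1$, because $0\leq\E_q\lambda(p^2)\leq1/p$. Lemma \ref{transfer} now gives $\langle e^P\rangle\ll1$, and Theorem \ref{mainthm} is proved.

We turn to Theorem \ref{rankthm}. Suppose that $\mathbb K$ has $n$ characters, of which $n_2$ are real. They form $(n+n_2)/2$ classes under complex conjugation, and for the groups allowed in the theorem this number is at most $7$. By Theorem \ref{mainthm} with $k=2$, there are $\gg Q^2$ newforms of square-free level $q\leq Q$ such that $L(\frac12,f\otimes\chi)\neq0$ for every character $\chi$ of $\mathbb K$. Since $|H_2^*(q)|\ll q$, there are $\gg Q$ levels $q\leq Q$ each carrying $\gg Q$ of these forms.

At each level, the set of forms with this property is stable under Galois conjugation, by Shimura's theorem \cite[Theorem 1]{Sh} and because the set of characters of $\mathbb K$ is stable. It therefore defines a quotient $A$ of the new part of $J_0(q)$, whose dimension is the number of forms in the set. We have $L(A,\chi,1)\neq0$ for every character $\chi$ of $\mathbb K$. By \cite[Corollary 14.3]{Ka}, the $\chi$-part of $A(\mathbb K)$ is finite whenever $L(A,\chi,1)\neq0$. Hence $A(\mathbb K)$ is finite. \qed

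\section{Appendix - Sums of Kloosterman sums}

Here we prove Proposition \ref{kloosterman}. In this section $a,b,c,d$ are the entries of $g=\left(\begin{smallmatrix}a&b\\ c&d\end{smallmatrix}\right)\in G=\mathrm{SL}_2(\mathbb R)$. As Haar measure we take Lebesgue measure in the coordinates $(b/d,c,d)$. Let $\Gamma=\Gamma_0(rD)$ and $\Gamma_\infty=\left(\begin{smallmatrix}1&\mathbb Z\\0&1\end{smallmatrix}\right)$. Let $\mathcal H$ be the Hilbert space of functions on $G$, square-integrable on $\Gamma\backslash G$, which satisfy $\phi(\gamma g)=\psi(d_\gamma)\phi(g)$ for $\gamma\in\Gamma$. We write $(\cdot,\cdot)$ for its inner product. For $(n,rD)=1$ define
\[
T_n\phi(g)=\frac1{\sqrt n}\sum_{n_1n_2=n}\psi(n_1)\sum_{j\ (\mathrm{mod}\ n_2)}\phi\bigg(\frac1{\sqrt n}\begin{pmatrix}n_1&j\\0&n_2\end{pmatrix}g\bigg).
\]

We use the spectral decomposition of $\mathcal H$ in the following form (see \cite{GJ}). The subspace of functions of mean zero, which is all of $\mathcal H$ if $\psi$ is non-principal, is the sum of the cuspidal and the continuous spectrum. It is a direct integral over $(\lambda,t)\in\mathcal S(r,\psi)$, on which $T_n$ acts by $\lambda(n)$ and the Casimir operator $\Omega$ acts by $\frac14+t^2$.

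\subsection{Poincar\'e series}
For $\gamma\in\Gamma_0(r)$ put
\[
w_1(\gamma)=\one_{rD\mid c_\gamma}\psi(a_\gamma),\qquad w_2(\gamma)=\psi(c_\gamma/r).
\]
Both weights are left invariant under $\Gamma_\infty$, and satisfy $w_i(\gamma\gamma')=w_i(\gamma)\psi(a_{\gamma'})$ for $\gamma'\in\Gamma$.

By a \emph{test function} we mean a smooth function $v(c,d)$ with $\|v\|_2\ll1$, supported where $|c|\ll1/X$ and $1/2\leq|d|\leq2$. For $n\geq1$ put
\[
F_{n,v}(g)=\frac1{\sqrt n}\,e\Big(\frac{nb}d\Big)v\Big(\frac c{\sqrt n},\frac d{\sqrt n}\Big),\qquad P^{(i)}_{n,v}(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(r)}w_i(\gamma)F_{n,v}(\gamma g).
\]
The functions $F_{n,v}$ are orthogonal in $L^2(\Gamma_\infty\backslash G)$ for different $n$, and they have norm $\|v\|_2$. The $P^{(i)}_{n,v}$ are smooth elements of $\mathcal H$ with compact support modulo $\Gamma$. They are orthogonal to the constants when $\psi$ is principal. Unfolding gives
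\begin{equation}\label{unfold}
(\phi,P^{(1)}_{n,v})=\int_{\Gamma_\infty\backslash G}\phi\,\overline{F_{n,v}}\,dg\qquad(\phi\in\mathcal H).
\end{equation}

\begin{lem}\label{largesieve}
For $i=1,2$, any test function $v$ and any complex numbers $a_n$,
\[
\Big\|\sum_{n\leq N}a_nP^{(i)}_{n,v}\Big\|^2\ll\Big(1+\frac N{rX}\Big)\sum_{n\leq N}|a_n|^2.
\]
\end{lem}

\begin{proof}
Let $F=\sum a_nF_{n,v}$. As $\gamma$ runs over $\Gamma_\infty\backslash\Gamma_0(r)$, the bottom rows of $\gamma g$ are distinct primitive vectors of the lattice $(r\mathbb Z\times\mathbb Z)g$, which has covolume $r$. If $F(\gamma g)\neq0$, the vector lies in a rectangle of area $O(N/X)$ centred at the origin. Such a rectangle contains $O(1+N/(rX))$ primitive vectors. Indeed, either its lattice points are collinear and at most two are primitive, or their number is bounded by a constant times the area over the covolume. Now apply Cauchy--Schwarz to the sum over $\gamma$ and unfold, noting that $[\Gamma_0(r):\Gamma]\leq D^2$.
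\end{proof}

\begin{lem}\label{hecke}
\begin{enumerate}
\item If $(n,rDn_0)=1$, then $(T_n\phi,P^{(1)}_{n_0,v})=(\phi,P^{(1)}_{n_0n,v})$ for all $\phi\in\mathcal H$.
\item If $p\equiv1\pmod D$ is prime and $p\nmid rn$, then $T_pP^{(i)}_{n,v}=P^{(i)}_{np,v}$ for $i=1,2$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\phi_j$ for the $j$th Fourier coefficient of $\phi$ along the upper unipotent subgroup. As $(n,n_0)=1$, only the terms with $n_1=1$ contribute to $(T_n\phi)_{n_0}$, and
\[
(T_n\phi)_{n_0}(g)=\sqrt n\,\phi_{n_0n}\big(\mathrm{diag}(n^{-1/2},n^{1/2})g\big).
\]
Part (1) follows from \eqref{unfold} on rescaling $(c,d)$ by $\sqrt n$.

For (2), let $\mathcal M$ be the set of integer matrices of determinant $p$ whose lower left entry is divisible by $r$. Extend $w_i$ to $\mathcal M$ by the same formulas. Since $p\equiv1\pmod D$, multiplying $\gamma\in\Gamma_0(r)$ on either side by an upper triangular integer matrix with diagonal entries $1$ and $p$ does not change $w_i$. Hence
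\[
T_pP^{(i)}_{n,v}(g)=\frac1{\sqrt p}\sum_{\xi\in\Gamma_\infty\backslash\mathcal M}w_i(\xi)F_{n,v}\Big(\frac{\xi g}{\sqrt p}\Big).
\]
According as the bottom row of $\xi$ is primitive or not, we may take
\[
\xi=\begin{pmatrix}p&0\\0&1\end{pmatrix}\gamma\qquad\text{or}\qquad\xi=\begin{pmatrix}1&j\\0&p\end{pmatrix}\gamma,
\]
with $\gamma\in\Gamma_\infty\backslash\Gamma_0(r)$ and $j\pmod p$. The first family gives $P^{(i)}_{np,v}(g)$. The second gives zero, because $\sum_je(nj/p)=0$.
\end{proof}

Let $\Pi$ be the orthogonal projection onto the special part of the spectrum.

\begin{lem}\label{amplify}
For $i=1,2$, any test function $v$ and $n\leq Q^{O(1)}$, we have
\[
\|\Pi P^{(i)}_{n,v}\|^2\ll Q^{O(\eps)}\frac n{rX}.
\]
\end{lem}

\begin{proof}
Let $Z=\max(Q,rX)$. Let $\mathcal P$ be the set of primes $p\leq Z$ with $p\equiv1\pmod D$ and $p\nmid rn$. For $|t_0|\leq Q^\eps$, GRH and partial summation give
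\[
2\sum_{p\in\mathcal P}\cos^2(t_0\log p)\log p=\frac Z{\varphi(D)}\Big(1+\Re\frac{Z^{2it_0}}{1+2it_0}\Big)+O(Z^{2/3})\gg\frac Z{(\log Z)^2}.
\]
For the last step, the real part is positive if $|t_0|\leq1/(2\log Z)$, and in any case it is at least $-(1+4t_0^2)^{-1/2}$.

Put $a_p=\cos(t_0\log p)\log p$. For a special pair and $p\in\mathcal P$ we have $\lambda(p)=2\cos(t\log p)$. It follows that $\sum_{p\in\mathcal P}a_p\lambda(p)\gg Z(\log Z)^{-2}$ whenever $|t-t_0|\leq(\log Z)^{-4}$. Let $\Pi_{t_0}$ be the projection onto these special pairs. By Lemmas \ref{hecke}(2) and \ref{largesieve},
\[
\frac{Z^2}{(\log Z)^4}\|\Pi_{t_0}P^{(i)}_{n,v}\|^2\ll\Big\|\sum_{p\in\mathcal P}a_pP^{(i)}_{np,v}\Big\|^2\ll\frac{nZ}{rX}\,Z\log Z.
\]
We sum this over $O(Q^\eps(\log Z)^4)$ values of $t_0$.
\end{proof}

\subsection{Kloosterman sums as inner products}
Let $v_1,v_2$ be test functions, and put $\mathcal U(c,d,c',d')=v_2(c',d')\overline{v_1(c,d)}$. We compute $(P^{(2)}_{h,v_2},P^{(1)}_{n,v_1})$ from \eqref{unfold}. Let $\gamma\in\Gamma_0(r)$ have lower left entry $m$, and let $a',b',c',d'$ be the entries of $\gamma g$. Then $c'd-d'c=m$, and for $m\neq0$ we have
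\[
\frac{b'}{d'}=\frac{a_\gamma}m-\frac d{md'},\qquad\frac bd=\frac{d'}{md}-\frac{d_\gamma}m.
\]
For $m>0$, we group the $\gamma$ according to $d_\gamma\pmod m$ and unfold the variable $b/d$ to the whole line. We then replace it by the variable $d'$, which introduces the Jacobian $1/|md|$. Finally we rescale $c,d$ by $\sqrt n$ and $d'$ by $\sqrt h$. The terms with this value of $m$ contribute
\begin{equation}\label{mterm}
\psi\Big(\frac mr\Big)\frac{S(h,n;m)}m\,I_{\mathcal U}\Big(\frac{\sqrt{hn}}m\Big),
\end{equation}
where
\[
I_{\mathcal U}(x)=\iiint e\Big(-x\Big(\frac d{d'}+\frac{d'}d\Big)\Big)\,\mathcal U\Big(c,d,\frac{x^{-1}+d'c}d,d'\Big)\frac{\mathrm dc\,\mathrm dd\,\mathrm dd'}{|d|}.
\]
The terms with $m\leq0$ involve only the values of $\mathcal U$ at points where $c'd-d'c\leq0$. All these expressions are linear in $\mathcal U$.

We now construct a kernel with $I_{\mathcal U}=\Phi$. Write
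\[
\Phi(x)=e(2x)\Phi_+(x)+e(-2x)\Phi_-(x),
\]
where $\Phi_\pm$ are supported in $[X/2,2X]$ and satisfy
\[
x^j\Phi_\pm^{(j)}(x)\ll_j\min(X,X^{-1/2})(1+|y|)^j.
\]
For $X\geq1$ this is the decomposition of $J_{k-1}$ into Hankel functions. For $X<1$ we take $\Phi_-=0$, and use $k\geq2$. Let $\rho$ be a smooth function supported in $[-1,1]$ with integral $1$, and let $\Delta=\frac14\min(1,X^{-1/2})$. With $x=(c'd-d'c)^{-1}$, put
\[
\mathcal U_\pm=\frac X{\Delta^2}\,|d|\,\rho(Xc)\,\rho\Big(\frac{d-1}\Delta\Big)\rho\Big(\frac{d'\pm1}\Delta\Big)\,e\Big(\frac{x(d\pm d')^2}{dd'}\Big)\Phi_\pm(x).
\]
Then $I_{\mathcal U_\pm}(x)=e(\pm2x)\Phi_\pm(x)$, and $\mathcal U_\pm$ vanishes unless $c'd-d'c>0$.

In the variables $Xc$, $Xc'$, $(d-1)/\Delta$ and $(d'\pm1)/\Delta$, the function $\mathcal U_\pm$ has bounded support. Since $X\Delta^2\leq1$, its derivatives of order $j$ in these variables are $O_j(X_0X\Delta^{-1}(1+|y|)^j)$. We expand it in a Fourier series in these four variables, and multiply by fixed cutoff functions equal to $1$ on its support. This gives
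\[
\mathcal U_\pm=X_0\sum_{\nu\in\mathbb Z^4}\theta_\nu\,v_{2,\nu}(c',d')\overline{v_{1,\nu}(c,d)},\qquad\theta_\nu\ll\Big(\frac{1+|y|}{1+|\nu|}\Big)^{10}.
\]
Here each $v_{i,\nu}$ is $(X/\Delta)^{1/2}$ times a cutoff function times an additive character. Its support has area $O(\Delta/X)$, so it is a test function. By \eqref{mterm} and Lemma \ref{hecke}(1), the sum in Proposition \ref{kloosterman} equals
\begin{equation}\label{innerproducts}
X_0\sum_\pm\sum_\nu\theta_\nu\big(\mathbb TP^{(2)}_{h,v_{2,\nu}},P^{(1)}_{n_0,v_{1,\nu}}\big),\qquad\mathbb T=\sum_n\alpha(n)T_n.
\end{equation}
The series for $\mathbb T$ converges in operator norm, because $\|T_n\|\ll n$.

\subsection{Proof of Proposition \ref{kloosterman}}
Write $P_1$ and $P_2$ for the two Poincar\'e series in a term of \eqref{innerproducts}. The spectral decomposition and \eqref{hypothesis} give
\[
|(\mathbb TP_2,P_1)|\leq B\,\|(1+|t|)^\eps P_2\|\,\|P_1\|+BQ^{3/4}\|\Pi P_2\|\,\|\Pi P_1\|.
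\]
Differentiating $P_2$ term by term, we have the crude bound
\[
\|(1+|t|)^2P_2\|\ll\|P_2\|+\|\Omega P_2\|\ll Q^{O(1)}(1+|\nu|)^2.
\]
By H\"older's inequality and Lemma \ref{largesieve}, it follows that
\[
\|(1+|t|)^\eps P_2\|\leq\|P_2\|^{1-\eps/2}\|(1+|t|)^2P_2\|^{\eps/2}\ll Q^{O(\eps)}(1+|\nu|)^\eps\Big(1+\frac h{rX}\Big)^{1/2}.
\]
We bound $\|P_1\|$ by Lemma \ref{largesieve} and the projections by Lemma \ref{amplify}. Summing over $\nu$, we find that \eqref{innerproducts} is
\[
\ll BQ^{O(\eps)}(1+|y|)^{10}X_0\bigg(\Big(1+\frac h{rX}\Big)^{1/2}\Big(1+\frac{n_0}{rX}\Big)^{1/2}+Q^{3/4}\frac{\sqrt{hn_0}}{rX}\bigg).
\]
Since $X_0\leq X$, the product of $X_0$ and the last bracket is
\[
\ll X_0+\sqrt{hn_0}\bigg(\sqrt{\frac{X_0}r}+\frac{Q^{3/4}}r\bigg).
\]
Finally $\sqrt{X_0/r}\leq X_0Q^{-3/4}+Q^{3/4}/r$, which completes the proof. \qed

\end{document}
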